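\documentclass[a4paper,10pt,parskip=half,abstract=true]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem*{ThmA}{Theorem~A}
\newtheorem*{ThmB}{Theorem~B}
\newtheorem*{CorC}{Corollary~C}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\hgt}{\operatorname{ht}}
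\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\bg}[1]{\mathbf{#1}}

\title{Navarro's question on character degrees in blocks\\ holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $B$ be a $p$-block of a finite group with defect group $D$, and let $h$ be the number of distinct heights of its irreducible characters. We prove that $D$ has derived length at most $h+C\log h$, where $C$ is an absolute constant. Thus the inequality $\dl(D)\le|\cd(B)|$ proposed by Navarro holds for all blocks and all primes up to a logarithmic term. Modulo the largest normal subgroup of the fusion system, the derived length of $D$ is at most $C\log h$. This order of growth is best possible.
\end{abstract}

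\section{Introduction}

Let $G$ be a finite group and $p$ a prime. Isaacs and Smith~\cite{IS} proved that $G$ is $p$-nilpotent if the characters of $p'$-degree in its principal block are all linear. For $p\ge5$, Giannelli, Rizo, Sambale and Schaeffer Fry~\cite{GRSS} showed that having only two such degrees forces $G$ to be $p$-solvable of $p$-length at most $2$, and they raised the problem of passing to arbitrary blocks.

For an arbitrary block $B$, the object that one can hope to control is its defect group $D$. Let $\cd(B)$ and $\hgt(B)$ be the sets of degrees and of heights of the characters in $\Irr(B)$, so that $|\hgt(B)|\le|\cd(B)|$. Navarro asked whether Taketa's inequality for $p$-groups extends to blocks, that is, whether
\[\dl(D)\le|\cd(B)|\]
(see \cite{Mz} and \cite[Question~A]{GMS}). This holds if $|\cd(B)|=1$ by Okuyama--Tsushima~\cite{OT}. It holds for principal blocks with at most three degrees by Mart\'inez~\cite{Mz} and Giannelli--Mart\'inez--Schaeffer Fry~\cite{GMS}. The stronger inequality $\dl(D)\le|\hgt(B)|$ was conjectured by Feng--Liu--Zhang~\cite{FLZ}. Its case $|\hgt(B)|=1$ is one half of Brauer's height zero conjecture, now a theorem~\cite{MNST,Ruh}. In \cite{GMS} it was proved for symmetric and alternating groups and for general linear groups in defining characteristic, and it was disproved in general by a solvable example. For bounds in terms of the largest height see \cite{GW} and the survey~\cite{Mor}.

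We show that both inequalities are asymptotically correct. Logarithms are to base $2$ unless indicated.

\begin{ThmA}
There is an absolute constant $C$ with the following property. If $B$ is a $p$-block of a finite group with defect group $D$ and $h=|\hgt(B)|$, then
\[\dl(D)\le h+C\log h.\]
In particular, $\dl(D)\le|\cd(B)|+C\log|\cd(B)|$.
\end{ThmA}

The constant does not depend on $p$. By the example in \cite{GMS}, the first inequality needs an error term. Theorem~A follows from a more precise result.

\begin{ThmB}
In the situation of Theorem~A, let $\cF$ be the fusion system of $B$ on $D$. There is a subgroup $Q\le D$, normal in $\cF$, such that
\[\dl(Q)\le h\qquad\text{and}\qquad\dl(D/Q)\le C\log h.\]
In particular, $\dl(D/\OO_p(\cF))\le C\log h$.
\end{ThmB}

The logarithm cannot be replaced by a function of slower growth. Indeed, for $k\ge3$ the principal $2$-block of $\fS_{2^k}$ has $\OO_2(\cF)=1$, $\dl(D)=k$ and $h\le2^k$. Theorem~B is a block analogue of Keller's theorem~\cite{Kel} that $\dl(G/\operatorname{F}(G))$ is logarithmic in the number of character degrees of a solvable group $G$. It also shows that Navarro's question has a positive answer whenever $\dl(D/\OO_p(\cF))\ge C\log\dl(D)$. We do not settle the exact inequality for the remaining blocks.

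For principal blocks we obtain a counterpart of the bound on the $p$-length in \cite{GRSS}.

\begin{CorC}
Let $h$ be the number of heights in the principal $p$-block of $G$. Then the Sylow $p$-subgroups of $G/\OO_{p',p}(G)$ have derived length at most $C\log 2h$. If $G$ is $p$-solvable, its $p$-length is at most $1+C\log2h$.
\end{CorC}

Our proofs use the classification of finite simple groups. In Section~2 we reduce the theorems to Proposition~\ref{simple} on quasisimple groups, which is proved in Sections~3 and~4. The main work in the reduction is to show that a permutation group or a linear group whose Sylow subgroups have large derived length gives rise to exponentially many heights (Propositions~\ref{perm} and~\ref{linear}).

\section{Reduction to quasisimple groups}

We write $\nu$ for the $p$-adic valuation. The notation $x\ll y$ means that $x\le Cy$ for an absolute constant $C$, and ``large'' means larger than an absolute constant. Our notation for characters and blocks follows \cite{Is,Nav}. Throughout this section we assume the next result.

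\begin{Prop}\label{simple}
Let $L$ be quasisimple with $p\nmid|\Z(L)|$, and put $o=\nu|\Out(L/\Z(L))|$. Let $b$ be a $p$-block of $L$ with defect group $R$. Let $\rho$ be the largest size of a set of characters $\theta\in\Irr(b)$ for which the numbers $\nu(\theta(1))$ differ pairwise by more than $o+1$. Then $\dl(R)\ll\log2\rho$.
\end{Prop}

\subsection{Blocks and normal subgroups}

We use the following standard facts without comment. A group of order $p^N>1$ has derived length at most $1+\log N$, and has an abelian subgroup of order at least $p^{\sqrt N}$. A permutation $p$-group whose orbits have length at most $p^k$ has derived length at most $k$. A finite $p$-subgroup of $GL_n$ over any field has derived length at most $1+\log n$. Every character $\Psi$ has an irreducible constituent $\psi$ with $\nu(\psi(1))\le\nu(\Psi(1))$.

\begin{Lem}\label{cover}
Let $M\unlhd G$, and let $B$ be a block of $G$ with defect group $D$ which covers a $G$-stable block $b$ of $M$.
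\begin{enumerate}[(i)]
\item If $\chi\in\Irr(B)$ has height zero, so do the constituents of $\chi_M$.
\item If $\theta\in\Irr(b)$ has height zero and extends to $DM$, then some character of height zero in $B$ lies over $\theta$.
\item If $\C_G(D\cap M)\le M$, then $B$ is the only block covering $b$, and $DM/M$ is a Sylow $p$-subgroup of $G/M$. If moreover $\theta\in\Irr(b)$ has height zero, then every $\chi\in\Irr(G|\theta)$ has height $\nu(\chi(1)/\theta(1))$.
\end{enumerate}
\end{Lem}
\begin{proof}
Parts (i) and (ii) are due to Murai \cite[Lemma~2.2 and Theorem~4.4]{Mur}. Part (iii) follows from \cite[9.17, 9.19, 9.20 and 9.26]{Nav}.
\end{proof}

The next lemma carries over to blocks a form of Taketa's argument due to Isaacs and Knutson~\cite{IK}.

\begin{Lem}\label{taketa}
If $Q$ is a normal $p$-subgroup of $G$ and $B$ is a block of $G$, then $\dl(Q)\le|\hgt(B)|$.
\end{Lem}
\begin{proof}
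View $B$ as a block algebra of $\mathcal OG$ for a sufficiently large $p$-modular system. Let $D\ge Q$ be a defect group and $i\in B^D$ a source idempotent. Since $\operatorname{Tr}_D^G(i)$ is a unit of $\Z(B)$, the number $|G:D|\chi(i)/\chi(1)$ is a unit for all $\chi\in\Irr(B)$ (see \cite[Section~3]{KLN}). Thus $\nu(\chi(i))$ is the height of $\chi$. Also, $\operatorname{Br}_D(i)$ is a primitive idempotent in a block of $\C_G(D)$ with defect group $\Z(D)$. The dimension of the corresponding projective module has $p$-part $|\C_G(D)|_p$. Hence the coefficient of $1$ in $i$ is a unit, and the rank of $\mathcal OGi$ has valuation $\nu|G|$.

The group $Q$ acts faithfully on $B$. So for $0\le j<\dl(Q)$ we may define $m_j$ as the least height of a character in $B$ which is non-trivial on $Q^{(j)}$. We claim that $m_j<m_{j+1}$.

Let $V$ afford a character realizing $m_{j+1}$. The $D$-module $iV$ has an irreducible constituent $\psi$ with $\nu(\psi(1))\le m_{j+1}$, and $\psi$ is non-trivial on $Q^{(j+1)}$. Write $\psi=\mu^D$ with $\mu$ a linear character of $U\le D$. Then $Q^{(j)}\not\le U$. Hence $(1_U)^D$ has an irreducible constituent $\psi'$ which is non-trivial on $Q^{(j)}$, and $\psi'(1)<\psi(1)$.

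Let $W$ be a lattice affording $\psi'$. The $B$-lattice $\mathcal OGi\otimes_{\mathcal OD}W$ is a summand of the induced lattice, and its rank has valuation $\nu|G:D|+\nu(\psi'(1))$. Therefore one of its irreducible constituents has height at most $\nu(\psi'(1))<m_{j+1}$. This constituent is non-trivial on $Q^{(j)}$, which proves the claim.
\end{proof}

\begin{Lem}\label{window}
Let $B$ be a block of $G$ with $h$ heights, and let $L$ be a component of $G$ with $p\nmid|\Z(L)|$. If $B$ covers a block $b$ of $L$ with defect group $R$, then $\dl(R)\ll\log2h$.
\end{Lem}
\begin{proof}
By the Fong--Reynolds theorem we may assume that $B$ covers a $G$-stable block of the layer of $G$. Let $N=L_1\cdots L_t$ be the product of the conjugates of $L$, and put $K=\C_G(N)$. Choose a block of $NK$ covered by $B$. It is the product of a block of $N$ and a block of $K$. Fix a character $\varphi$ in the latter.

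Given $\theta\in\Irr(b)$, transport it to characters $\theta_i$ of the $L_i$ by elements of $G$. Then $\theta_1\cdots\theta_t\varphi$ lies in the chosen block of $NK$, and hence under some $\chi\in\Irr(B)$. With $o$ as in Proposition~\ref{simple} we have
\[0\le\nu(\chi(1))-t\nu(\theta(1))-\nu(\varphi(1))\le\nu|G:NK|\le to+\nu(t!)\le t(o+1).\]
Thus $h\ge\rho$, and Proposition~\ref{simple} applies.
\end{proof}

\subsection{Thin actions}

Clifford theory replaces a group by a central extension of one of its subgroups. The following definition is stable under this operation.

\begin{Def}
A \emph{spectrum} of a finite group $\Gamma$ is a set $\{\nu(\chi(1)):\chi\in\Irr(\wt T|\lambda)\}$, where $T\le\Gamma$ has $p'$-index, $\wt T$ is a central extension of $T$ by a $p'$-group $Z$, and $\lambda\in\Irr(Z)$.

An action of $\Gamma$ on a set $X$ is \emph{$h$-thin} if there is a set $\mathcal H$ of at most $h$ integers such that, for every $x\in X$, some spectrum $\mathcal S_x$ of $\Gamma_x$ satisfies $\nu|\Gamma:\Gamma_x|+\mathcal S_x\subseteq\mathcal H$.
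\end{Def}

\begin{Lem}\label{spec}
\begin{enumerate}[(i)]
\item Let $M\unlhd G$ and $\varphi\in\Irr(M)$. Suppose that $p\nmid\chi(1)/\varphi(1)$ for some $\chi\in\Irr(G|\varphi)$. Then $\{\nu(\psi(1)/\varphi(1)):\psi\in\Irr(G|\varphi)\}$ is a spectrum of $G/M$, with $T=G_\varphi/M$.
\item Every spectrum of $\Gamma$ contains $0$, and contains a spectrum of each quotient of $\Gamma$. In particular, $\nu|\Gamma:\Gamma_x|$ takes at most $h$ values in an $h$-thin action.
\item Let $\Gamma$ act $h$-thinly on $X$, and let $\Gamma_1\le\Gamma$ act on $X_1$. Suppose that every stabilizer $(\Gamma_1)_y$ with $y\in X_1$ contains some $\Gamma_x$ with $x\in X$ as a subgroup of $p'$-index. Then the group induced by $\Gamma_1$ on $X_1$ acts $h$-thinly.
\end{enumerate}
\end{Lem}
\begin{proof}
In (i), the index $|G:G_\varphi|$ is prime to $p$. The cohomology class attached to $\varphi$ has a projective representation of $p'$-degree, so it has $p'$-order. The claim now follows from the theory of character triples \cite[Chapter~11]{Is}.

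For (ii), extend $\lambda$ to $Z\times P$, where $P$ is a Sylow $p$-subgroup of $\wt T$, and induce. This gives $\chi\in\Irr(\wt T|\lambda)$ of $p'$-degree. If $N\unlhd\Gamma$, apply (i) to a constituent of $\chi$ on the preimage of $T\cap N$.

For (iii), use (ii) and replace $\mathcal H$ by $\mathcal H-\nu|\Gamma:\Gamma_1|$.
\end{proof}

\subsection{Permutation groups}

In this subsection ``block'' means block of imprimitivity, except where we write ``$p$-block''. Singletons and the whole set count as blocks. We first treat the giants.

\begin{Lem}\label{giant}
Let $n=p^k$. If $\fA_n$ or $\fS_n$ has a spectrum of size at most $h$, then $k\ll\log2h$.
\end{Lem}
\begin{proof}
We may assume that $k$ is large. Let $T$, $\wt T$, $Z$ and $\lambda$ afford the spectrum. Then $T\le\fS_n$ contains a Sylow $p$-subgroup of $\fA_n$, so it is transitive and its blocks have $p$-power size.

Let $\Sigma_1,\dots,\Sigma_t$ be any block system. Since $T$ normalizes $\prod_i\Alt(\Sigma_i)$, it contains a Sylow $p$-subgroup of each $\Alt(\Sigma_i)$. Let $F_i$ be the subgroup generated by $Z$ and the $p$-elements in the preimage of $T\cap\Alt(\Sigma_i)$. An element of $\wt T$ fixing $\Sigma_i$ pointwise centralizes $F_i$, because commutation with it is a homomorphism $F_i\to Z$ which kills these generators. Thus $N=F_1\cdots F_t\unlhd\wt T$ is a central product over $Z$.

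Put $b_0=p$ if $p$ is odd and $b_0=4$ if $p=2$. Let $\Sigma$ be minimal among the blocks of size greater than $b_0$, and put $t=n/|\Sigma|$.

\textbf{Case 1:} $t\ge n^{1/10}$.\\
Use the block system of $\Sigma$. The group $F_i/Z$ has non-abelian Sylow $p$-subgroups. By the main theorem of \cite{NT}, the maximum $e$ of $\nu(\alpha(1))$ over $\alpha\in\Irr(F_i|\lambda)$ is therefore positive. For $\theta=\theta_1\cdots\theta_t\in\Irr(N|\lambda)$, let $m(\theta)$ be the least value of $\nu(\chi(1))$ with $\chi\in\Irr(\wt T|\theta)$. Let $\theta'$ arise from $\theta$ by replacing one factor $\theta_i$ with a character $\alpha$ attaining $e$. We claim that
\[m(\theta')\le m(\theta)+e+k+1.\]
Let $U/N$ be a Sylow $p$-subgroup of $\wt T_\theta/N$. There is $\psi\in\Irr(U|\theta)$ with $\nu(|\wt T:U|\psi(1))\le m(\theta)$. The subgroup $U_1=F_i\C_U(F_i)$ has index at most $p^{k+1}$ in $U$, because $t\le p^k$ and $F_i/Z$ contains a Sylow $p$-subgroup of $\Alt(\Sigma_i)$. Choose an irreducible constituent $\theta_i\xi$ of $\psi_{U_1}$, where $\xi\in\Irr(\C_U(F_i))$. Its degree divides $\psi(1)$. Inducing $\alpha\xi$ to $\wt T$ proves the claim.

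Start from a character $\theta$ with $m(\theta)=0$ and replace its factors one at a time. At the end $m(\theta)\ge te$. Hence $h\ge te/(e+k+1)\ge2^{k/10}/(k+2)$, as required.

\textbf{Case 2:} $t<n^{1/10}$.\\
Let $\Sigma_0$ be a maximal block properly contained in $\Sigma$, so that $|\Sigma_0|\le b_0$. Put $m=|\Sigma|/|\Sigma_0|\ge n^{9/10}/p^2$ and $n^*=mt$. The stabilizer $T_\Sigma$ acts primitively on the $m$ translates of $\Sigma_0$ in $\Sigma$. The image of its normal subgroup $T\cap\Alt(\Sigma)$ contains a Sylow $p$-subgroup of $\fA_m$, and hence a $p$-cycle or a double transposition. By Jordan's theorems this image contains $\fA_m$. So the group $T^*$ induced on all $n^*$ translates of $\Sigma_0$ has a normal subgroup $\fA_m^t$. It also contains a Sylow $p$-subgroup of $\fA_{n^*}$.

Suppose that $|\Sigma_0|=1$. Then $\wt T$ has a component which is a central extension of $\fA_m$ by a $p'$-group. Applying Lemma~\ref{window} to a $p$-block of maximal defect over $\lambda$ gives $\log_pm-1\ll\log2h$, and we are done.

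Suppose that $|\Sigma_0|>1$. Let $K$ be the kernel of $\wt T\to T^*$. Choose $\chi\in\Irr(\wt T|\lambda)$ of $p'$-degree and a constituent $\varphi$ of $\chi_K$. We claim that $\varphi$ has at most $p^{5n^*}$ conjugates. For $p=2$ this follows from $|K/Z|\le24^{n^*}$.

Let $p$ be odd, and form $F_i$ and $N$ for the block system of $\Sigma_0$. By the Frattini argument, $F_i/Z$ has index less than $p$ in its normalizer in $\fS_p$. In particular $|K:N|\le p^{n^*}$. Some constituent $\theta$ of $\chi_N$ is invariant under a Sylow $p$-subgroup, which permutes the $F_i$ transitively. Hence the $i$-th factor of any conjugate of $\theta$ lies in a fixed $\N_{\wt T}(F_i)$-orbit, of length less than $p$. So $\theta$ has at most $p^{n^*}$ conjugates, each lying under at most $|K:N|$ irreducible characters of $K$. The claim follows.

By Lemma~\ref{spec}(i), the group $T'=\wt T_\varphi/K$ affords a spectrum of size at most $h$ and contains a Sylow $p$-subgroup of $\fA_{n^*}$. Moreover,
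\[|T'|\ge(m!/2)^tp^{-5n^*}\ge\bigl(m/(3p^5)\bigr)^{n^*}.\]
If $T'$ had a block of size $\beta$ with $2\le\beta\le b_0$, then $|T'|\le(\beta!)^{n^*/\beta}(n^*/\beta)!\le(p^2\sqrt n)^{n^*}$. This would give $n^{2/5}\le3p^9$, which is false for large $k$. So $T'$, whose degree is at least $p^{k-2}$, falls under Case~1 or under Case~2 with $|\Sigma_0|=1$.
\end{proof}

We call a permutation group $\Gamma\le\Sym(\Omega)$ \emph{$h$-thin} if its action on the subsets of $\Omega$ is $h$-thin. Put $f(\Delta)=\nu|\Gamma:\Gamma_\Delta|$ for $\Delta\subseteq\Omega$. Let $p^{\kappa(\Gamma)}$ be the largest orbit length of a Sylow $p$-subgroup $P$ of $\Gamma$.

\begin{Lem}\label{easy}
\begin{enumerate}[(i)]
\item Let $\Lambda$ be a $P$-orbit of length $p^k$ and let $0\le j\le k$. Then $P$ has a block $E\subseteq\Lambda$ of size $p^j$, and every such block satisfies $\nu|\Gamma:\Gamma_\Lambda\cap\Gamma_E|=\nu|P:P_E|=k-j$.
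\item If $\Gamma$ is $h$-thin, then $f(\Delta)\le h\kappa(\Gamma)$ for all $\Delta$.
\item If $\Gamma$ is $h$-thin, so is the group induced on each orbit. If in addition $\Gamma$ is transitive and $\Sigma'\subseteq\Sigma$ are blocks, then the group induced by $\Gamma_\Sigma$ on the translates of $\Sigma'$ in $\Sigma$ is $h$-thin.
\end{enumerate}
\end{Lem}
\begin{proof}
In (i), the existence of $E$ and the value of $|P:P_E|$ are clear. The images of $E$ under $\Gamma_\Lambda\ge P$ cover all points of $\Lambda$ equally often, so their number is divisible by $p^{k-j}$. The subgroup $P_E$ gives the opposite inequality.

For (ii), if $S$ is a Sylow $p$-subgroup of $\Gamma_\Delta$, then $S_\omega$ stabilizes $\Delta\cup\{\omega\}$. So adding a point increases $f$ by at most $\kappa(\Gamma)$. Now use that $f(\emptyset)=0$ and that $f$ takes at most $h$ values.

Part (iii) follows from Lemma~\ref{spec}(iii). The stabilizer of a non-empty subset of $\Sigma$ lies in $\Gamma_\Sigma$, and for the empty subset we use $\Sigma$ itself.
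\end{proof}

The counting in the next proof refines that of Cameron, Neumann and Saxl~\cite{CNS}.

\begin{Lem}\label{prim}
If $\Gamma$ is primitive and $h$-thin, then $\kappa(\Gamma)\ll h$ and $\dl(P)\ll\log2h$.
\end{Lem}
\begin{proof}
Let $n=|\Omega|$. Since $\dl(P)\le\kappa(\Gamma)\le\log_pn$, we may assume that $\log_pn$ is large.

Suppose first that $\log|\Gamma|\le n^{1/3}$. Then $\Gamma$ does not contain $\fA_n$, so every non-identity element moves at least $\sqrt n$ points \cite[Corollary~3]{LS}. Let $\phi(j)$ be the largest number of orbits of a subgroup of order $p^j$, and let $j<\nu|\Gamma|$. A subgroup of order $p^{j+1}$ has at least $\sqrt n/p^{j+1}$ non-trivial orbits. Each of them splits under one of its maximal subgroups, and there are fewer than $p^{j+1}$ of these. Hence
\[\phi(j)\ge\phi(j+1)+\sqrt n/p^{2j+2}.\]

Assume that $p^{12(j+1)}\le n$, so that $\phi(j)-\phi(j+1)\ge\log|\Gamma|$. Choose $R$ of order $p^j$ with $\phi(j)$ orbits. It stabilizes $2^{\phi(j)}$ subsets. It lies in fewer than $|\Gamma|$ subgroups of order $p^{j+1}$, each stabilizing at most $2^{\phi(j+1)}$ subsets. So $R$ is a Sylow $p$-subgroup of some $\Gamma_\Delta$.

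It follows that $\nu|\Gamma|\le h$ or $\log_pn\ll h$. In the second case we take $j=0$ and obtain $\nu|\Gamma|\le h\log_pn\ll h^2$ from Lemma~\ref{easy}(ii). Both claims follow in either case.

Now suppose that $\log|\Gamma|>n^{1/3}$. By \cite[Theorem~1.1]{Mar} we have $\fA_m^r\le\Gamma\le\fS_m\wr\fS_r$, acting on $r$-tuples of $u$-subsets of $\{1,\dots,m\}$ with $u\le m/2$. As $\log|\Gamma|\le mr\log(mr)$ and $n=\binom mu^r$ is large, we have $ur\le3$. Let $p^k$ be the largest power of $p$ less than $m$, and let $\Lambda\subset\{1,\dots,m\}$ have size $p^k$. Let $\Delta$ be the set of tuples whose first entry is contained in $\Lambda$. Then $\Gamma_\Delta$ fixes the first coordinate, stabilizes $\Lambda$, and induces $\Alt(\Lambda)$ or $\Sym(\Lambda)$. By Lemmas~\ref{spec}(ii) and~\ref{giant}, $\log_pn\le3(k+1)\ll\log2h$.
\end{proof}

\begin{Prop}\label{perm}
The Sylow $p$-subgroups of an $h$-thin permutation group have derived length $\ll\log2h$.
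\end{Prop}
\begin{proof}
We may assume that $\Gamma$ is transitive.

\textbf{Step 1:} $\kappa(\Gamma)\ll h$.\\
Let $\Sigma_1$ be maximal among the blocks of $p$-power size. A Sylow $p$-subgroup of $\Gamma_{\Sigma_1}$ is transitive on $\Sigma_1$, so $\log_p|\Sigma_1|<h$ by Lemma~\ref{easy}(i) and (iii). We may thus assume that $\Sigma_1\ne\Omega$. Let $\Sigma_2$ be a minimal block properly containing $\Sigma_1$. Lemma~\ref{prim} applies to the action on the translates of $\Sigma_1$ in $\Sigma_2$. It remains to bound the length $p^k$ of a $P$-orbit $\Lambda$ on the translates of $\Sigma_2$.

For each $P$-orbit of translates choose the $P$-orbit of a point in one of them, and let $\Theta$ be the union of these sets. Since $|\Sigma_2|$ is not a power of $p$, the $P$-invariant set $\Theta$ meets every translate in a non-empty proper subset. For a $P$-block $E\subseteq\Lambda$, let $\Delta$ consist of all points of the translates in $E$, together with the points of $\Theta$ in the translates outside $\Lambda$. The translates contained in $\Delta$ form $E$, and those disjoint from $\Delta$ form $\Lambda\setminus E$. Hence $P_E\le\Gamma_\Delta\le\Gamma_\Lambda\cap\Gamma_E$. By Lemma~\ref{easy}(i), $f$ takes all the values $0,\dots,k$. So $k<h$.

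\textbf{Step 2.}\\
Let $e$ be the maximum of $f$. By Step~1 and Lemma~\ref{easy}(ii), $e\ll h^2$. We may assume that $|\Omega|>2e+1$. Choose a block $\Sigma$ minimal subject to $|\Sigma|>2e+1$, and let $\overline\Gamma$ be the group induced on its translates. We claim that $\nu|\overline\Gamma|\le e$.

Suppose not. We colour the translates, starting with a single colour. Let $S\ne1$ be a Sylow $p$-subgroup of the group preserving the current colouring. Choose a non-trivial $S$-orbit $\Lambda$ and a proper $S$-block $E\subset\Lambda$, and give $E$ and $\Lambda\setminus E$ two new colours. By Lemma~\ref{easy}(i), this reduces the $p$-part of the order of the stabilizer. After at most $e+1$ steps we have a colouring, with colours in $\{0,\dots,2e+2\}$, whose stabilizer has index divisible by $p^{e+1}$. Let $\Delta$ contain exactly $c$ points from each translate of colour $c$. Then $f(\Delta)>e$, a contradiction.

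Finally, let $\Sigma'$ be a maximal block properly contained in $\Sigma$. Then $|\Sigma'|\le2e+1$. The derived length of $P$ is at most the sum of the derived lengths of the Sylow $p$-subgroups in three actions: on $\Sigma'$, on the translates of $\Sigma'$ in $\Sigma$, and on the translates of $\Sigma$. The first and third are $\ll\log(2e+2)$, and the second is bounded by Lemma~\ref{prim}.
\end{proof}

\subsection{Linear groups}

For a permutation $x$ of $m$ points, let $\ell(x)$ be $m$ minus the number of cycles of $x$.

\begin{Lem}\label{average}
Let $A$ be a subgroup of an abelian permutation group $A^*$. The average of $2^{-\ell(x)}$ over any coset of $A$ in $A^*$ is at most $|A|^{-1/3}$.
\end{Lem}
\begin{proof}
We use induction on the number of points. Let $O$ be an orbit of $A^*$, let $A_0$ be the kernel of $A$ on $O$, and put $n=|A:A_0|\le|O|$. The given coset is a union of $n$ cosets of $A_0$, and at most one of them acts trivially on $O$. The others have no fixed point on $O$, so $O$ contributes at least $n/2$ to $\ell(x)$. Apply the induction hypothesis to $A_0$ on the complement of $O$, and use that $(1+(n-1)2^{-n/2})/n\le n^{-1/3}$ for all $n\ge1$.
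\end{proof}

\begin{Prop}\label{linear}
Let $V$ be a finite faithful $\mathbb F_pH$-module on which $H$ acts $h$-thinly. Let $K\unlhd H$ be a $p'$-group with $K=\operatorname{F}^*(K)$. Then every $p$-subgroup of $H/\C_H(K)$ has derived length $\ll\log2h$.
\end{Prop}
\begin{proof}
We may assume that $K$ is a product of components, or an $r$-group for a prime $r\ne p$. In the second case we pass to a critical subgroup \cite[Theorem~5.3.11]{Gor}, and so assume that $K/\Z(K)$ is elementary abelian.

\textbf{Step 1: Homogeneous components.}\\
Write $V=\bigoplus_{\omega\in\Omega}V_\omega$ as the sum of its homogeneous components for $K$. For $\Delta\subseteq\Omega$, a Sylow $p$-subgroup of $H_\Delta$ fixes a vector $v$ with support exactly $\Delta$, because a $p$-group fixes a non-zero vector in every non-zero module in characteristic $p$. Then $H_v$ has $p'$-index in $H_\Delta$. By Lemma~\ref{spec}(iii) and Proposition~\ref{perm}, the Sylow $p$-subgroups of the group induced on $\Omega$ have derived length $\ll\log2h$.

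An element fixing every $\omega$ and centralizing every $K/\C_K(V_\omega)$ centralizes $K$. So it suffices to consider the action of $H_1=H_\omega$ on $K_1=K/\C_K(V_\omega)$ for one $\omega$. If $K_1$ is a product of components, we further replace it by the product of those in one $H_1$-orbit. The module $V_\omega$ is faithful and homogeneous for $K_1$.

Let $W$ be an irreducible $K_1$-submodule of $V_\omega$. Put $\mathbb F=\operatorname{End}_{K_1}(W)$, $|\mathbb F|=p^f$ and $d=\dim_{\mathbb F}W$. Let $X$ consist of the $\mathbb F_p$-linear automorphisms of $W$ which normalize $K_1$ and act on it like an element of $H_1$. Then $X/\mathbb F^\times\cong H_1/\C_{H_1}(K_1)$.

Write $V_\omega=W\otimes_{\mathbb F}V'$. The group $H_1$ permutes the subspaces $w\otimes V'$ in the same way as $X$ permutes the lines $\mathbb Fw$, and distinct subspaces meet trivially. A Sylow $p$-subgroup of the stabilizer of $w\otimes V'$ fixes a non-zero vector $v$ in it, and then $\nu|H_1:H_v|=\nu|X:X_w|$. Since $H_v\le H_1$, we conclude that
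\begin{equation}\label{values}
\nu|X_w|\text{ takes at most }h\text{ values for }0\ne w\in W.
\end{equation}
It remains to bound the derived length of a Sylow $p$-subgroup $P$ of $X$.

\textbf{Step 2: A tensor decomposition.}\\
Let $X_0$ be the $\mathbb F$-linear part of $X$, and put $P_0=P\cap X_0$. Then $P/P_0$ is cyclic. We claim that, modulo its centre, $K_1$ is a product of $m\ge0$ commuting non-abelian subgroups which are permuted by $P_0$, with a kernel of bounded derived length.

For a product of components this is clear, since $K_1$ is a $p'$-group and outer automorphism groups of simple groups have bounded derived length. If $K_1$ is an $r$-group, then $\Z(K_1)$ is cyclic and $P_0$ acts faithfully on the symplectic space $U=K_1/\Z(K_1)$, of order $d^2$. By the structure of the Sylow subgroups of symplectic groups \cite{Weir,CF}, $P_0$ permutes the summands of a decomposition $U=U_1\perp\dots\perp U_m$, and each stabilizer induces a metabelian group on its summand. We take the preimages of the $U_i$.

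Let $\overline P\le\fS_m$ be the group induced by $P_0$. It suffices to show that $\nu|\overline P|\ll h^2$, and we may assume that $m$ is large. Over the algebraic closure of $\mathbb F$, the module $W$ becomes $W_1\otimes\dots\otimes W_m$ with $\dim W_i\ge2$, and $P_0$ permutes the factors. In particular $d\ge2^m$. We also have
\begin{equation}\label{small}
\log|X_0/\mathbb F^\times|\le d^{1/4}.
\end{equation}
Indeed, for an $r$-group the left side is at most $\log(|U|\,|GL(U)|)\ll(\log d)^2$. For a product of components we have $d=d_1^m$, where $d_1=\dim W_1$. By Schur's bound in Jordan's theorem and the $2$-generation of simple groups, the left side is then $\ll md_1^3+m\log m$.

Let $A$ be an abelian subgroup of $\overline P$ of maximal order. A $p$-group acting projectively in characteristic $p$ fixes a complete flag. So we can choose a $P_0$-invariant family of complete flags in the $W_i$. In the graded module of the resulting filtration of the tensor product, $P_0$ permutes a basis of lines in the same way as it permutes the tuples in $\prod_i\{1,\dots,\dim W_i\}$. Hence the dimension of the fixed space of $P_0$ is at most the number of $A$-orbits on these tuples. An element $x\in A$ fixes a proportion at most $2^{-\ell(x)}$ of them. Lemma~\ref{average} gives
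\begin{equation}\label{fix}
\dim\C_W(P)/\dim W\le|A|^{-1/3}.
\end{equation}

\textbf{Step 3: Counting stabilizers.}\\
For $0\le j\le\nu|X|$, let $\phi(j)$ be the maximum of $\dim\C_W(R)/\dim W$ over the subgroups $R\le X$ of order $p^j$. Here dimensions are taken over $\mathbb F_p$. We have $\phi(0)=1$. We also have $\phi(j+1)\ge\phi(j)/p$, since the fixed space of a group of order $p$ has at least $1/p$ of the dimension of the module.

By \eqref{small}, $\log_p|X|\le3fd^{1/4}$. Suppose that $\phi(j)-\phi(j+1)\ge3d^{-3/4}$, and let $R$ attain $\phi(j)$. There are fewer than $|X|$ subgroups of order $p^{j+1}$ containing $R$. Their fixed spaces have codimension at least $\log_p|X|$ in $\C_W(R)$, so they do not cover it. Thus $\nu|X_w|=j$ for some $w\ne0$. By \eqref{values} this happens for at most $h$ values of $j$. Therefore
\[\phi(j)\ge p^{-h}-3jd^{-3/4}\qquad\text{for all }j.\]

Take $j=\min\{\nu|X|,\ \nu|X_0|+h+1\}$, so that $j\le(h+2)d^{1/4}$. If $j=\nu|X|$, then $\phi(j)\le|A|^{-1/3}$ by \eqref{fix}. Otherwise every subgroup of order $p^j$ induces at least $p^{h+1}$ automorphisms of $\mathbb F$, and $\phi(j)\le p^{-h-1}$ by Galois descent. So either $\nu|A|\le3h+3$, or $\phi(j)\le p^{-h-1}$.

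In the first case $\nu|\overline P|\le(3h+3)^2$. In the second case $d^{1/2}\le6(h+2)p^h$, and
\[\nu|\overline P|\le m/(p-1)\le\log_pd\ll h.\qedhere\]
\end{proof}

\subsection{Components}

To apply Proposition~\ref{perm} to a set of components, we need two characters that can serve as colours.

\begin{Lem}\label{colours}
Let $L$ be quasisimple of order divisible by $p$, with $p\nmid|\Z(L)|$. Let $\Theta$ be one of the following:
\begin{enumerate}[(a)]
\item the set of characters of height zero in a non-nilpotent block $b$ of $L$;
\item the set of characters of $p'$-degree in $\Irr(L|\lambda)$, where $\lambda\in\Irr(\Z(L))$.
\end{enumerate}
Let $A$ be the group of automorphisms of $L$ which centralize $\Z(L)$ and stabilize $\Theta$. Let $S$ be a Sylow $p$-subgroup of $A$, and put $\widehat L=(L\rtimes S)/\OO_p(L\rtimes S)$. Then $\Theta$ contains two characters which extend to $\widehat L$ and are not $A$-conjugate.
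\end{Lem}
\begin{proof}
The group $L$ is normal of $p$-power index in $\widehat L$. Let $\cE$ be the set of characters in $\Theta$ which extend to $\widehat L$. It is not empty: restrict a character of height zero in the block covering $b$, or a character of $p'$-degree over $\lambda$.

Suppose that $\cE$ lies in one $A$-orbit. This orbit has $p'$-length, and its $S$-fixed points are all conjugate under $\N_A(S)$. So $\cE$ is the set of these fixed points, and $p\nmid|\cE|$. All members of $\cE$ have the same degree $\theta(1)$.

In case (b), every $S$-invariant member of $\Theta$ extends, because $L$ is perfect \cite[Corollary~8.16]{Is}. Summing the squares of the degrees over $\Irr(L|\lambda)$ gives $|\cE|\theta(1)^2\equiv|L:\Z(L)|\equiv0\pmod p$, a contradiction.

In case (a), let $\widehat b$ be the block of $\widehat L$ covering $b$. It is not nilpotent \cite{Cab}. Let $R$ be a defect group and $\mathfrak f$ the focal subgroup of $\widehat b$. Since $\widehat L=LR$, the index $|\widehat L:\widehat L'|$ divides $|R:\mathfrak f|$, and the characters of height zero in $\widehat b$ are the extensions of the members of $\cE$. The sum of the squares of their degrees is $|\cE|\,|\widehat L:\widehat L'|\,\theta(1)^2$. By Kessar--Linckelmann--Navarro \cite[Theorem~1.1 and the remarks following it]{KLN}, for a non-nilpotent block this sum is divisible by $p\,|R:\mathfrak f|\,|\widehat L:R|_p^2$. Hence $p$ divides $|\cE|$, again a contradiction.
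\end{proof}

The use of tensor induction and of Lemma~\ref{cover}(iii) in the next proof follows \cite{GRSS}.

\begin{Prop}\label{comp}
Let $L$ be a component of a finite group $Y$ with $p\mid|L|$, and let $N$ be the product of its conjugates. Suppose that $\Z(N)$ lies in a central $p'$-subgroup $Z$ of $Y$, and that one of the following holds:
\begin{enumerate}[(a)]
\item $D$ is a defect group of a block $B$ of $Y$ with at most $h$ heights, and $B$ covers a $Y$-stable block $b_N$ of $N$ whose factor on $L$ is not nilpotent;
\item $D$ is a Sylow $p$-subgroup of $Y$, and for some $\lambda\in\Irr(Z)$ the degrees in $\Irr(Y|\lambda)$ have at most $h$ distinct $p$-parts.
\end{enumerate}
Then $\dl(D/\C_D(N))\ll\log2h$.
\end{Prop}
\begin{proof}
Let $\Omega=\{L_1,\dots,L_t\}$ be the set of conjugates of $L$, and let $M$ be the kernel of the action on $\Omega$. In case (b), let $B$ be a block of maximal defect over $\lambda$. By Lemma~\ref{window}, $\dl(D\cap N)\ll\log2h$.

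The group $M/N\C_Y(N)$ has bounded derived length. Also, $D\cap N\C_Y(N)$ is a defect group of a block of a central product, so it equals $(D\cap N)\C_D(N)$. It therefore suffices to bound $\dl(DM/M)$.

Lemma~\ref{colours} gives two distinct $A$-orbits of characters of $L$, which we call \emph{colours} $0$ and $1$. As $\N_Y(L)$ acts through $A$, conjugation by $Y$ defines these colours unambiguously on every $L_i$. A character $\theta_1\cdots\theta_t$ of $N$ has \emph{type} $\Delta\subseteq\Omega$ if $\theta_i$ has colour $1$ for $L_i\in\Delta$ and colour $0$ otherwise.

We claim that, for every $p$-subgroup $R\le Y_\Delta$, some character of type $\Delta$ extends to $RN$. Choose one $L_i$ from each $R$-orbit. The automorphisms induced by $\N_R(L_i)$ lie in a conjugate of the group $S$ of Lemma~\ref{colours}. So some $\theta_i$ of the required colour extends to a character of $L_i\rtimes\N_R(L_i)$ whose kernel contains all $p$-elements centralizing $L_i$. Tensor induction \cite[Chapter~10]{Nav2} yields a character of $(L_1\times\dots\times L_t)\rtimes R$ extending a product of characters of the required colours.

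The kernel of the natural map from this group onto $NR$ is generated by a central $p'$-subgroup and by $p$-elements centralizing all the $L_i$. The first acts trivially because all $\theta_i$ lie over the same character of $\Z(N)$. The latter act trivially by our choice of extensions. This proves the claim.

In case (a), the Fong--Reynolds theorem allows us to replace $Y$ by the stabilizer of a block $b_M$ of $M$ covered by $B$. We keep the colours already defined. A defect group of $b_M$ meets every $L_i$ non-trivially, so its centralizer lies in $M$. Thus Lemma~\ref{cover}(iii) applies to $Y$ and to every $Y_\Delta$. Let $R$ be a defect group of the block of $Y_\Delta$ covering $b_M$. By the claim and Lemma~\ref{cover}(ii), this block contains a character $\psi$ of height zero over a character of type $\Delta$.

In case (b), let $R$ be a Sylow $p$-subgroup of $Y_\Delta$. Inducing the extension from $RNZ$ gives $\psi\in\Irr(Y_\Delta|\lambda)$ of $p'$-degree over a character of type $\Delta$.

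In both cases let $\varphi$ be a constituent of $\psi_M$. Then $p\nmid\psi(1)/\varphi(1)$. All constituents of $\varphi_N$ have type $\Delta$, so $Y_\varphi\le Y_\Delta$. In case (a), $\Irr(Y|\varphi)\subseteq\Irr(B)$, and $\chi\in\Irr(Y|\varphi)$ has height $\nu(\chi(1)/\varphi(1))$. In case (b), $\varphi$ has $p'$-degree and lies over $\lambda$. By the Clifford correspondence and Lemma~\ref{spec}(i), the permutation group $Y/M$ is $h$-thin. Now apply Proposition~\ref{perm}.
\end{proof}

\subsection{Proof of the main results}

A block $B$ of $G$ is \emph{reduced} if every block of a normal subgroup covered by $B$ is $G$-stable, and every normal subgroup having a nilpotent block covered by $B$ lies in $\Z(G)\OO_p(G)$. By the Fong--Reynolds and K\"ulshammer--Puig theorems, every block is basic Morita equivalent to a reduced block (see \cite[Proposition~6.1]{EL} and \cite{AE}). Such an equivalence preserves the defect group, the fusion system and the heights \cite[Chapter~9]{Lin}.

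\begin{Thm}\label{reduced}
Let $B$ be a reduced block of $G$ with defect group $D$ and $h$ heights. Then $\dl(D/\OO_p(G))\ll\log2h$.
\end{Thm}
\begin{proof}
Put $Q=\OO_p(G)$ and $Y=G/Q$. Note that $\OO_{p'}(G)\le\Z(G)$. By \cite[Theorem~9.9]{Nav}, $B$ dominates a block $\overline B$ of $Y$ with defect group $\overline D=D/Q$, and then $\hgt(\overline B)\subseteq\hgt(B)$. Fix $\chi_0\in\Irr(\overline B)$ of height zero. Lemma~\ref{cover} gives the following.
\begin{quote}
$(*)$ If $Q\C_G(Q)\le M\unlhd G$ and $\xi$ is a constituent of $(\chi_0)_M$, then $p\nmid\chi_0(1)/\xi(1)$. If $\varphi$ lies in the block of $\xi$ and $\varphi(1)=\xi(1)$, then every $\chi\in\Irr(G|\varphi)$ lies in $B$ and has height $\nu(\chi(1)/\varphi(1))$.
\end{quote}

Since $\OO_p(Y)=1$, the centre of $\operatorname{F}^*(Y)$ is a $p'$-group, and $\overline D$ acts faithfully on $\operatorname{F}^*(Y)$. The group $\operatorname{F}^*(Y)$ is the product of $K=\OO_{p'}(\operatorname{F}^*(Y))$ and of normal subgroups $N$, each generated by a conjugacy class of components of order divisible by $p$. We bound the derived length of the group induced by $\overline D$ on each factor.

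\textbf{Case 1:} $N\le Q\C_G(Q)/Q$.\\
As $Q\C_G(Q)/Q\cong\C_G(Q)/\Z(Q)$, the components of $N$ are quotients of components of $G$ by central $p$-subgroups. Since $B$ is reduced, it covers a stable block of the product of these components of $G$, and the factors of this block are not nilpotent. These properties are preserved modulo central $p$-subgroups. Moreover, $\Z(N)$ lies in the image of $\OO_{p'}(G)$. So Proposition~\ref{comp}(a) applies to $\overline B$.

\textbf{Case 2:} $N\not\le Q\C_G(Q)/Q$.\\
Then $N$ centralizes $Q\C_G(Q)/Q$. Apply $(*)$ to the preimage $M$ of $\C_Y(N)$. The character $\xi$ is trivial on $Q$, so $N$ fixes it. By Lemma~\ref{spec}(i), the group $T=G_\xi/M$ has $p'$-index in $G/M$ and has a central extension $\wt T$ by a $p'$-group which affords a spectrum of size at most $h$. Since $T$ contains $N/\Z(N)$, we can apply Proposition~\ref{comp}(b) to each class of components of $\wt T$ lying over $N/\Z(N)$. This gives the required bound.

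\textbf{Case 3:} The factor $K$.\\
Put $\Phi=Q\cap\Phi(G)$ and $V=Q/\Phi$. Then $V$ is elementary abelian, and it has a complement in $G/\Phi$ by a theorem of Gasch\"utz \cite[III.4.4]{Hup}. Let $M=\C_G(V)$ and $H=G/M$. We claim that $H$ acts $h$-thinly on $\Irr(V)$.

Let $v\in\Irr(V)$. As $V$ is complemented, $v$ extends to a linear character $\hat v$ of $G_v$ of $p$-power order. Let $S/M$ be a Sylow $p$-subgroup of $G_v/M$. By $(*)$, a constituent of $(\chi_0)_M$ extends to the preimage of a Sylow $p$-subgroup of $H$. So a suitable conjugate $\xi$ extends to $S$. Then $\varphi=\hat v_M\xi$ is irreducible and extends to $S$. It agrees with $\xi$ on $p$-regular elements, so it lies in the same block. Also $\varphi_Q$ is a multiple of $v$, and hence $G_\varphi\le G_v$.

Inducing an extension of $\varphi$ from $S$ gives $\psi\in\Irr(G_v|\varphi)$ with $p\nmid\psi(1)/\varphi(1)$. By Lemma~\ref{spec}(i), the Clifford correspondence and $(*)$, some spectrum $\mathcal S_v$ of $H_v$ satisfies $\nu|H:H_v|+\mathcal S_v\subseteq\hgt(B)$. This proves the claim.

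Let $K_0/Q=\C_K(V)$. Then $K_0/\Phi$ is $p$-nilpotent, and hence so is $K_0$ \cite[VI.6.3]{Hup}. Thus $K_0\le Q\OO_{p'}(G)$, and $\C_K(V)$ is central in $Y$. By coprime action, a $p$-element which centralizes the image of $K$ in $H$ centralizes $K$. Proposition~\ref{linear}, applied to this image, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
If $h=1$, then $D$ is abelian \cite{MNST,Ruh} and we take $Q=D$. If $h\ge2$, we may assume that $B$ is reduced. Then $Q=\OO_p(G)$ is normal in $\cF$. Theorem~B follows from Lemma~\ref{taketa} and Theorem~\ref{reduced}, and it implies Theorem~A.
\end{proof}

\begin{proof}[Proof of Corollary C]
We may assume that $\OO_{p'}(G)=1$. A principal block is nilpotent exactly when the group is $p$-nilpotent, so the principal block of $G$ is reduced. Now apply Theorem~\ref{reduced}. For the last assertion, recall that the $p$-length of a $p$-solvable group is at most the derived length of its Sylow $p$-subgroups \cite{HH,Bry}.
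\end{proof}

\section{Alternating groups}

We use the description of the ordinary and spin blocks of the symmetric groups in \cite{Ols}. Let $H(\mu)$ denote the product of the hook lengths of a partition $\mu$.

\begin{Prop}\label{alt}
Proposition~\ref{simple} holds if $L/\Z(L)$ is an alternating group.
\end{Prop}
\begin{proof}
We may assume that $s=\dl(R)$ is large. Then $o\le1$, and either $L=\fA_n$, or $p$ is odd and $L=2.\fA_n$. Let $\widehat b$ be a block of $\fS_n$ or $2.\fS_n$ covering $b$, and let $w$ be its weight. Its defect groups are isomorphic to Sylow $p$-subgroups of $\fS_{pw}$, so $w\ge p^{s-1}$.

For a partition $\mu$ of $w$, consider the label in $\widehat b$ whose $p$-quotient has one component equal to $\mu$ and all others empty. For a spin block we use the $p$-bar quotient and put $\mu$ in one of its $(p-1)/2$ unrestricted components. The hook lengths, or bar lengths, of this label which are divisible by $p$ are $p$ times the hook lengths of $\mu$. So there is $\chi_\mu\in\Irr(\widehat b)$ with
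\[\nu(\chi_\mu(1))=\nu(n!)-w-\nu(H(\mu)).\]

Put $v=\lfloor w/p\rfloor$. The partition $\gamma_i=(i(p-1),(i-1)(p-1),\dots,p-1)$ is a $p$-core of size $c_i=(p-1)i(i+1)/2$. For $i\le\sqrt{v/p}$ we have $c_i\le v$. Let $\mu_i$ be the partition of $w$ with $p$-core $(w-pv)$ and $p$-quotient $(\gamma_i,(v-c_i),\emptyset,\dots,\emptyset)$. Then
\[\nu(H(\mu_i))=v+\nu((v-c_i)!).\]
Since $c_{i+1}-c_i=(p-1)(i+1)$, consecutive values differ by at least $\lfloor(i+1)/2\rfloor$. This is at least $4$ for $i\ge7$.

Each $\chi_{\mu_i}$ has a constituent in $b$, and passing to it lowers the valuation of the degree by at most $1$. Hence $\rho\ge\sqrt{v/p}-7\ge p^{(s-3)/2}-7$, and $s\ll\log2\rho$.
\end{proof}

\section{Sporadic groups and groups of Lie type}

The group $R$ embeds in $L/\Z(L)$. If this simple group is sporadic, or of Lie type and bounded rank, it has a faithful representation of bounded degree over some field. Then $\dl(R)$ is bounded and there is nothing to prove.

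So we may assume that $L$ is a central quotient of $\bg G^F$, where $\bg G$ is simple and simply connected of classical type and large rank $n$. Here $F$ is a Frobenius map defining a structure over a field with $q=\ell^f$ elements, where $\ell$ is prime. Let $\bg G\hookrightarrow\wt{\bg G}$ be a regular embedding and $\wt{\bg G}^*$ the dual group. Then the centralizers of semisimple elements in $\wt{\bg G}^*$ are connected. We refer to \cite{CE04} for Lusztig series and Jordan decomposition.

\begin{Prop}\label{defining}
Proposition~\ref{simple} holds if $p=\ell$.
\end{Prop}
\begin{proof}
The adjoint representation gives $\dl(R)\ll\log n$, and we have $o\le\nu(2f)\le f$. We may assume that $R\ne1$. Then, for some $\lambda\in\Irr(\Z(\bg G^F))$, the block $b$ contains all characters in $\Irr(\bg G^F|\lambda)$ other than the Steinberg character (see \cite[Chapter~6]{CE04}).

Choose an $F$-stable Levi subgroup $\bg M$ of $\wt{\bg G}$ such that $[\bg M,\bg M]\cong SL_{n-2}$ acts naturally on the standard module and fixes a non-zero vector. Then $[\bg M,\bg M]\cap\Z(\bg G)=1$. So $\lambda$ extends to a linear character of $\bg M^F/[\bg M,\bg M]^F$, which corresponds to an element $s\in\Z(\bg M^*)^F$. All characters in $\cE(\wt{\bg G}^F,s)$ lie over $\lambda$.

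The centralizer of $s$ contains $\bg M^*$. It therefore has an $F$-stable simple component of classical type and rank at least $n-3$. For each $1\le j\le(n-4)/2$, this component has a unipotent character whose degree has $p$-part $q^j$ or $q^j/2$ (see the proof of \cite[Proposition~3.2]{GMS}). Jordan decomposition and restriction to $\bg G^F$ preserve the $p$-parts of degrees. Thus $b$ contains characters $\theta_j$ with $\nu(\theta_j(1))\in\{fj,fj-1\}$. Taking $j$ divisible by $4$ gives $\rho\ge\lfloor(n-4)/8\rfloor$, as required.
\end{proof}

\begin{Prop}\label{cross}
Proposition~\ref{simple} holds if $p\ne\ell$.
\end{Prop}
\begin{proof}
Assume that $\dl(R)$ is large. Let $\wt b$ be a block of $\wt{\bg G}^F$ covering the block of $\bg G^F$ which dominates $b$. Then $R$ is a section of a defect group of $\wt b$. If $\chi\in\Irr(\wt b)$ is trivial on $\Z(\bg G^F)_p$, then $\chi$ has a constituent in $b$, and passing to it lowers the valuation of the degree by at most $o$.

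\textbf{Step 1: Passage to a unipotent block.}\\
Let $s$ be the semisimple $p'$-element labelling $\wt b$. Let $\bg H^*$ be its centralizer in $\wt{\bg G}^*$, and let $\bg H$ be dual to $\bg H^*$. There is a unipotent block $b'$ of $\bg H^F$ whose defect groups are isomorphic to those of $\wt b$, together with a height preserving bijection $\Irr(b')\to\Irr(\wt b)$. We distinguish two cases.

If $p$ is odd and $\bg G$ is not of type $A$, this is Enguehard's theorem \cite[Theorem~1.4]{Eng}. In this case $\Z(\bg G^F)_p=1$.

If $p=2$ or $\bg G$ is of type $A$, then $\bg H^*$ is a Levi subgroup, and we use the equivalence of Bonnaf\'e--Rouquier and Bonnaf\'e--Dat--Rouquier \cite{BR,BDR}. It sends the series of a $p$-element $t$ to the series of $st$. If $t\in[\bg H^*,\bg H^*]^F$, the resulting characters are trivial on $\Z(\bg G^F)_p$.

It therefore suffices to find many characters of $b'$, in series labelled by $p$-elements of $[\bg H^*,\bg H^*]^F$, whose defects differ pairwise by more than $2o+1$.

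\textbf{Step 2: A factor of large weight.}\\
Each $F$-orbit of simple components of $\bg H^*$ gives a classical group $X$ over a field with $q_1$ elements, where $q_1$ is a power of $q$. Unipotent degrees and indices of Levi subgroups do not depend on the isogeny type. So for calculations we may take $X$ to be $GL^\eta$ with $\eta=\pm1$, or a symplectic or special orthogonal group.

Suppose that $p$ is odd. Let $e$ be the order modulo $p$ of $\eta q_1$ in type $A$, and of $q_1^2$ in the other types. Put $q_2=q_1^e$, and choose $\epsilon=\pm1$ with $p\mid q_2-\epsilon$. The block $b'$ assigns to $X$ a core or cocore and a weight $w$. Its defect group has an abelian normal subgroup whose quotient is the direct product of the Sylow $p$-subgroups of the groups $\fS_w$ \cite{FS82,FS89,CE94}.

Suppose that $p=2$. Then $b'$ is the principal block, and it contains all series labelled by $2$-elements \cite[Theorem~21.14]{CE04}. Put $q_2=q_1^2$, $\epsilon=1$ and $w=\lfloor\operatorname{rank}(X)/2\rfloor-1$.

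In either case we can choose $X$ so that $\dl(R)\ll\log_pw$. In particular $\log_pw$ is large. The group $X$ has a Levi subgroup with a factor $GL_w^\epsilon(q_2)$. Put $a=\nu(q_2-\epsilon)\ge1$. Since $q_2$ is a power of $\ell^f$, we have $\nu(f)\le a$. The $p$-part of the order of the group of outer diagonal automorphisms is at most $p^{a+2}$. Hence $o\le2a+3$.

\textbf{Step 3: The characters.}\\
Let $\zeta\in GL_1^\epsilon(q_2^p)\le GL_p^\epsilon(q_2)$ have order $p^{a+1}$. For $0\le j\le w/(4p)$, let $t_j\in SL_w^\epsilon(q_2)$ be block diagonal with $j$ blocks $\zeta$, with $j$ blocks $\zeta^{-1}$, and with the identity elsewhere. This defines a $p$-element of $[\bg H^*,\bg H^*]^F$ whose centralizer is a Levi subgroup. In $X$ the centralizer is $Y_j\times X_j$, where
\[Y_j=GL_{2j}^\epsilon(q_2^p)\qquad\text{or}\qquad Y_j=GL_j^\epsilon(q_2^p)^2,\]
and $X_j$ is a classical group of the same kind as $X$. Let $\bg M_j\le\bg H$ be the dual Levi subgroup.

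If $p=2$, let $\lambda_j$ be the trivial character of $\bg M_j^F$. If $p$ is odd, consider the unipotent block of $\bg M_j^F$ which is principal on $Y_j$, has the same core or cocore as $b'$ on $X_j$, and agrees with $b'$ on the other factors. Its weight on $X_j$ is $w-2pj$. Its unipotent characters form a basic set \cite{Geck}, so one of them, $\lambda_j$, has height zero.

The character $\chi_j=\pm R_{\bg M_j}^{\bg H}(\hat t_j\lambda_j)$ is irreducible and has the same defect $d_j$ as $\lambda_j$. It lies in $b'$. For odd $p$ this follows from the main theorem of \cite{CE94}, and for $p=2$ from Step~2.

For odd $p$, a unipotent block of weight $w$ of $X$ has defect $wa+\nu(w!)$. Also $\nu(q_2^p-\epsilon)=a+1$ and $\nu((2pj)!)=2j+\nu((2j)!)$. Therefore
\[d_0-d_j=2j(p-1)a+\nu\binom w{2pj}+\delta_j,\qquad\delta_j\in\Bigl\{0,\ \nu\binom{2j}j\Bigr\}.\]
For $p=2$ we have $d_0-d_j=\nu|X:Y_j\times X_j|$, and the rank of $X_j$ is $8j$ less than that of $X$. The order formulas give $d_0-d_j=\sigma j+O(\log w)$, where $\sigma=2a+4\nu(q_1-\eta)$ in type $A$ and $\sigma=6a+4$ in the other types.

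In all cases, $d_0-d_j=\sigma j+O(\log_pw)$ with $\sigma\ge a$ and an absolute implied constant. Let $j$ run over the multiples of $\lceil c\log_pw\rceil$, for a sufficiently large absolute constant $c$. The corresponding defects differ pairwise by more than $4a+7\ge2o+1$. Hence $w/(p\log_pw)\ll\rho$, and $\dl(R)\ll\log_pw\ll\log2\rho$.
\end{proof}

Together with the opening paragraph of this section, Propositions~\ref{alt}, \ref{defining} and~\ref{cross} establish Proposition~\ref{simple}. This completes the proofs of Theorems~A and~B and of Corollary~C.

\end{document}
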